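\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Dist}{Dist}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\SU{{\rm SU}}
\def\SO{{\rm SO}}
\def\Sp{{\rm Sp}}
\def\Spin{{\rm Spin}}

\begin{document}

\title[Self-extensions for finite groups of Lie type]
{Self-extensions of representations of finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which finite groups of Lie type have, in their defining characteristic, an irreducible representation that extends itself nontrivially. Apart from five small groups, they are the symplectic groups over the prime field.
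\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The irreducible representations of a finite group of Lie type in its defining characteristic $p$ were classified by Steinberg. Much less is known about their extensions. Even the first case, that of an irreducible representation by itself, has been understood in general only when the characteristic or the field is large compared with the rank. We call a non-split extension of this kind a \emph{self-extension}.

A reductive algebraic group has no self-extensions. By a theorem of Andersen \cite{An}, neither do its Frobenius kernels, except in type $C_n$ with $p=2$. The finite group $\SL_2(p)$ does have them. In 1985 Humphreys \cite{Hu1} found further examples for $\Sp_4(p)$, and suggested that type $C_n$ is exceptional in this respect; see also \cite[Chapter 12]{Hu2}. We prove that this is so, with no condition on the characteristic, the field or the rank.

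Let $k$ be an algebraic closure of $\F_p$, let $G$ be a simple, simply connected algebraic group over $k$, and let $\Gamma$ be the finite group of fixed points of a Steinberg endomorphism $F$ of $G$. Twisted groups, including those of Suzuki and Ree, are allowed. Representations are over $k$ unless we say otherwise. Here is the vanishing theorem.

\begin{thm}
\label{thm:main}
Suppose that $\Gamma$ is perfect, and is not one of the groups $\Sp_{2n}(p)$, $n\geq 1$. Then for every irreducible representation $L$ of $\Gamma$,
$$
\Ext^1_\Gamma(L,L)=0.
$$
\end{thm}

Here $\Sp_2(p)=\SL_2(p)$, and $\Spin_{2n+1}(2)$ is identified with $\Sp_{2n}(2)$.

\begin{rem}
The closest earlier results are those of Bendel, Nakano and Pillen. If $h$ is the Coxeter number, they proved the vanishing for $p\geq 3(h-1)$ \cite{BNP1,BNP2}, and for all $p$ when the order of the field is a sufficiently high power of $p$ in terms of $h$ \cite{BNP3}. For a fixed field these hypotheses allow only finitely many groups. For some families of small rank all extensions have been computed; see for example \cite{AJL,Si1,Si2}.

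As a special case of Theorem \ref{thm:main}, no irreducible representation of $\GL_n(q)$ has a self-extension when $n\geq 3$, for any power $q$ of $p$. Indeed, such a representation stays irreducible on $\SL_n(q)$, which has index prime to $p$.
\end{rem}

We turn to the symplectic groups. Number the simple roots of $\Sp_{2n}$ so that $\alpha_n$ is long, and let $\omega_1,\dots,\omega_n$ be the fundamental weights. Write $V$ for the natural representation and $V^F$ for its Frobenius twist.

\begin{thm}
\label{thm:sp}
Let $\Gamma=\Sp_{2n}(p)$, and let $L$ be the irreducible representation with highest weight $\lambda=\sum a_i\omega_i$, where $0\leq a_i<p$.
\begin{enumerate}
\item
If $p$ is odd, then
$$
\Ext^1_\Gamma(L,L)\cong \Ext^1_{\Sp_{2n}}(L\otimes V^F,\,L\otimes V).
$$
This space has dimension at most $1$, and is zero unless $a_n$ is $(p-3)/2$ or $(p-1)/2$.
\item
If $p=2$ and $n\geq 3$, then
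$$
\Ext^1_\Gamma(L,L)\cong
\begin{cases}
k & \text{if $\lambda=\omega_1+\cdots+\omega_{n-1}$},\\
0 & \text{otherwise}.
\end{cases}
$$
\end{enumerate}
\end{thm}

\begin{rem}
For $p\geq 3(h-1)$, it was shown in \cite{BNP1} that $a_n$ must lie in an interval of length about $h$ near $p/2$. Both values in (1) occur for all $n$ and all odd $p$: Tiep and Zalesskii \cite{TZ} showed that the two Weil modules have self-extensions. Pillen \cite{Pi} constructed self-extensions from the algebraic group. Part (1) falls short of listing the weights which have a self-extension, since the condition on $a_n$ is not sufficient (Remark \ref{rem:not-sufficient}).
\end{rem}

The two theorems answer Humphreys' question completely.

\begin{cor}
\label{cor:list}
Some irreducible representation of $\Gamma$ has a self-extension if and only if $\Gamma$ is $\Sp_{2n}(p)$ for some $n\geq1$, or is one of
$$
\SU_3(2),\quad G_2(2),\quad {}^2B_2(2),\quad {}^2G_2(3),\quad {}^2F_4(2).
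$$
\end{cor}

The plan of the proof has a parallel in the work of Adler and Prasad \cite{AP} on $p$-adic groups. To show that a constituent of a non-split principal series has no self-extension, they use the principal series of both the inducing representation and its Weyl conjugate, and apply Frobenius reciprocity in the long exact sequence. In higher rank they use Shapiro's lemma and the spectral sequence of a normal subgroup, until the characters of an abelian subgroup rule out all the unwanted terms.

We take similar steps with the infinitesimal kernel $G_F$ of $F$ and a maximal torus $T$. The passage from $\Gamma$ to $G_FT$, in Section \ref{sec:prelim}, is the method of Bendel, Nakano and Pillen. The principal series of $G_FT$ are the baby Verma modules. The Euler--Poincar\'e pairing, which settles the remaining case in \cite{AP}, is not available, because the cohomological dimension is infinite. In its place we prove Proposition \ref{prop:wall}, which is the main new point. We pass from a principal series to the opposite one, one simple reflection at a time, and find that an extension must become visible at one of these steps. Each step involves only one root, and this is why the Coxeter number never appears.

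\section{Preliminary results for Theorem \ref{thm:main}}
\label{sec:prelim}

Our reference for algebraic groups is \cite{Ja}. Fix an $F$-stable maximal torus $T$ in an $F$-stable Borel subgroup $B=TU$, whose roots we call positive. Let $X$ be the weight lattice, $W$ the Weyl group, $w_0$ its longest element, and $\theta$ the highest root. Put $U^w=wUw^{-1}$ and $U^-=U^{w_0}$. For a root $\beta$, let $e_\beta^{(c)}$ be the usual divided powers in the distribution algebra $\Dist(G)$, and put $f_\beta^{(c)}=e_{-\beta}^{(c)}$. For a dominant weight $\nu$ we have the irreducible module $L(\nu)$, the Weyl module $\Delta(\nu)$ and the dual Weyl module $\nabla(\nu)$, all of highest weight $\nu$. The pull-back of a $G$-module $M$ along $F$ is denoted $M^F$.

Fix a $W$-invariant Euclidean norm on $X\otimes\R$. The weights of $\nabla(\nu)$ have norm at most $|\nu|$. Also,
\begin{equation}
\label{eq:norm}
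\text{if $\xi$ is dominant and $\gamma\geq\xi$, then $|\gamma|\geq|\xi|$.}
\end{equation}

The map $F^*$ on $X\otimes\R$ is $q$ times an isometry preserving the dominant chamber, for a real number $q>1$. There are two cases.
\begin{itemize}
\item
In the \emph{ordinary case}, $q$ is a power of $p$ and $F^*=q\sigma$, where $\sigma$ is an automorphism of the Dynkin diagram. Put $q_\beta=q$ for all roots $\beta$.
\item
In the \emph{Suzuki--Ree case}, $G$ has type $B_2$ or $F_4$ with $p=2$, or type $G_2$ with $p=3$, and $q=p^m\sqrt p$. Put $q_\beta=p^m$ for $\beta$ long, and $q_\beta=p^{m+1}$ for $\beta$ short.
\end{itemize}
Let $G_F$ be the scheme-theoretic kernel of $F$, and write $H_F=H\cap G_F$ for a subgroup $H$. The group $G_F$ is normal, and $F$ identifies $G/G_F$ with $G$. The algebra $\Dist(U_F^w)$ has as a basis the products, in any fixed order, of the $e_\beta^{(c_\beta)}$ with $w^{-1}\beta>0$ and $0\leq c_\beta<q_\beta$. We have $\Dist(G_F)=\Dist(U_F^-)\Dist(T_F)\Dist(U_F)$, as well as the $W$-conjugates of this identity.

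By \cite[Theorem 13.3]{St}, the irreducible representations of $\Gamma$ are the restrictions of the $L(\lambda)$ such that
$$
0\leq\langle\lambda,\alpha^\vee\rangle<q_\alpha\quad\text{for all simple roots $\alpha$}.
$$
From now on, $L=L(\lambda)$ is one of these. For $w\in W$, let $v_w$ span its weight space $L_{w\lambda}$.

A vector in a $G_FT$-module is called \emph{$w$-primitive} if it is a nonzero weight vector fixed by $U_F^w$. Let $N$ be a finite-dimensional $G$-module. The component of $y\in L\otimes N$ in $L_{w\lambda}\otimes N$ has the form $v_w\otimes\ell_w(y)$, and we call $\ell_w(y)\in N$ the \emph{leading term} of $y$. The next lemma is standard.

\begin{lemma}
\label{lem:leading}
Let $w\in W$.
\begin{enumerate}[(a)]
\item
$L=\Dist(U_F^{ww_0})v_w$.
\item
The map $\ell_w$ is injective on the $U_F^w$-fixed vectors of $L\otimes N$. Thus the fixed vectors of weight $w\lambda+\gamma$ form a space of dimension at most $\dim N_\gamma$.
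\item
If $y$ is $w$-primitive, and $\alpha$ is a simple root with $\langle\lambda,\alpha^\vee\rangle=0$ and $q_\alpha>1$, then $e_{w\alpha}\ell_w(y)=0$.
\item
The $T$-module $\Hom_{G_F}(L,L\otimes N)$ embeds in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conjugation we may take $w=1$. The space $\Dist(U_F^-)v_1=\Dist(G_F)v_1$ is stable under $B$, since $G_F$ is normal. For a simple root $\alpha$ it contains $v_{s_\alpha}$, which is a multiple of $f_\alpha^{(a)}v_1$ with $a=\langle\lambda,\alpha^\vee\rangle<q_\alpha$. So it is stable under $s_\alpha$ too, and is a $G$-submodule. This proves (a).

A $U_F$-fixed vector $y$ is a $U_F$-homomorphism $L^*\to N$, and $\ell_1(y)$ is its value on a lowest weight vector of $L^*$. This vector generates $L^*$ under $U_F$, by (a) applied to $L^*$. It is killed by $e_\alpha$ if $\langle\lambda,\alpha^\vee\rangle=0$. This proves (b) and (c). The embedding in (d) is $\psi\mapsto\ell_1(\psi(v_1))$.
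\end{proof}

Enumerate the dominant weights as $\nu_0=0,\nu_1,\nu_2,\dots$, so that $\nu_i<\nu_j$ implies $i<j$. The following proposition is due to Bendel, Nakano and Pillen \cite{BNP4}; see \cite{BNPPSS} for general $F$.

\begin{prop}
\label{prop:shapiro}
Let $I$ be the $G\times G$-module $k[G]$, restricted to $G$ along $g\mapsto(g,F(g))$. Then
$$
\Ext^j_\Gamma(L,L)\cong\Ext^j_G(L,L\otimes I)\quad\text{for all $j$}.
$$
Moreover, $I$ is the union of $G\times G$-submodules $k=I_0\subset I_1\subset\cdots$, and as $G$-modules
$$
I_i/I_{i-1}\cong\nabla(\nu_i)\otimes(\Delta(\nu_i)^*)^F.
$$
\end{prop}

\begin{proof}
The Lang map $g\Gamma\mapsto gF(g)^{-1}$ identifies $G/\Gamma$ with $G$, so $I$ is induced from the trivial representation of $\Gamma$. Induction is exact because $G/\Gamma$ is affine, and the first assertion is Shapiro's lemma. The second is the good filtration of $k[G]$ \cite[II.4.20]{Ja}, whose factors are the exterior tensor products of $\nabla(\nu)$ with $\Delta(\nu)^*$.
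\end{proof}

\begin{lemma}
\label{lem:normal}
Let $\nu\neq0$ be dominant, and suppose that all weights of $N$ have norm at most $|\nu|$. Then $\Hom_G(L\otimes\Delta(\nu)^F,L\otimes N)=0$, and restriction gives an isomorphism
$$
\Ext^1_G(L\otimes\Delta(\nu)^F,L\otimes N)\cong
\Hom_G\bigl(\Delta(\nu)^F,\Ext^1_{G_F}(L,L\otimes N)\bigr).
$$
The latter space embeds in $\Ext^1_{G_FT}(L\otimes F^*\nu,\,L\otimes N)$.
\end{lemma}

Here and below, an element of $F^*X$ is regarded as a character of $G_FT$ that is trivial on $G_F$.

\begin{proof}
Write $\Ext^j_{G_F}(L,L\otimes N)=(Y^j)^F$. The spectral sequence of the normal subgroup $G_F$ reads
$$
\Ext^i_G(\Delta(\nu),Y^j)\Longrightarrow\Ext^{i+j}_G(L\otimes\Delta(\nu)^F,L\otimes N).
$$
By Lemma \ref{lem:leading}(d), the weights of $Y^0$ have norm at most $|\nu|/q$. By \eqref{eq:norm}, none of them is $\geq\nu$. Now $\Ext^i_G(\Delta(\nu),\nabla(\eta))=0$ for all $i$ when $\eta\neq\nu$ \cite[II.4.13]{Ja}. By induction on $\eta$, it follows that $\Ext^i_G(\Delta(\nu),L(\eta))=0$ unless $\eta\geq\nu$. So the row $j=0$ vanishes, which gives the first two assertions. The embedding is evaluation at a highest weight vector.
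\end{proof}

Put
$$
E(\nu)=\Ext^1_G(L\otimes\Delta(\nu)^F,\,L\otimes\nabla(\nu)),
\qquad
D_i=\Ext^1_G(L,L\otimes I_i).
$$

\begin{cor}
\label{cor:filtration}
We have $D_0=0$, and for $i\geq1$ there is an exact sequence
$$
0\longrightarrow D_{i-1}\longrightarrow D_i\longrightarrow E(\nu_i).
$$
The space $\Ext^1_\Gamma(L,L)$ is the union of the $D_i$.
\end{cor}

\begin{proof}
The first assertion is \cite[II.2.12]{Ja}. The rest follows from Proposition \ref{prop:shapiro} and the vanishing of $\Hom$ in Lemma \ref{lem:normal}, since $\Ext^1_G(L,-)$ commutes with direct limits.
\end{proof}

\section{Principal series and simple reflections}
\label{sec:wall}

In this section $N$ is a finite-dimensional $G$-module, and $\xi\in F^*X$ is such that
\begin{equation*}
\tag{$*$}
\text{no weight $\gamma$ of $N$ satisfies $\gamma\geq\xi$.}
\end{equation*}
By \eqref{eq:norm}, this holds for $\xi=F^*\nu$ in the situation of Lemma \ref{lem:normal}.

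Consider the principal series, or baby Verma module,
$$
Z=\Dist(G_FT)\otimes_{\Dist(U_FT)}(\lambda+\xi),
$$
with generator $z_0$. Frobenius reciprocity identifies $\Hom_{G_FT}(Z,M)$ with the space of $U_F$-fixed vectors of weight $\lambda+\xi$ in $M$. In particular, there is an exact sequence
\begin{equation}
\label{eq:ps}
0\longrightarrow J\longrightarrow Z\longrightarrow L\otimes\xi\longrightarrow0.
\end{equation}

\begin{lemma}
\label{lem:frobenius}
$\Ext^1_{G_FT}(L\otimes\xi,L\otimes N)\cong\Hom_{G_FT}(J,L\otimes N)$.
\end{lemma}

\begin{proof}
By ($*$), no weight of $L\otimes N$ is $\geq\lambda+\xi$. Hence $\Hom_{G_FT}(Z,L\otimes N)=0$. In any extension of $Z$ by $L\otimes N$, the weight $\lambda+\xi$ is maximal. So the lift of $z_0$ of that weight is fixed by $U_F$, and the extension splits. Now use the long exact sequence of \eqref{eq:ps}.
\end{proof}

Choose a reduced expression $w_0=s_{\alpha(1)}\cdots s_{\alpha(l)}$, and put
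$$
x_t=s_{\alpha(1)}\cdots s_{\alpha(t)},\qquad
\beta_t=x_{t-1}\alpha(t),\qquad
a(t)=\langle\lambda,\alpha(t)^\vee\rangle,
$$
with $x_0=1$. Each positive root occurs exactly once among the $\beta_t$. Define vectors in $Z$ by
$$
z_t=f_{\beta_t}^{(a(t))}z_{t-1}.
$$
Then $z_t$ has weight $x_t\lambda+\xi$, and its image in $L\otimes\xi$ is nonzero.

\begin{defn}
Let $a(t)=\sum_j d_jp^j$ be the expansion in base $p$. An integer $c$ is \emph{critical at $t$} if $c=(d_j+1)p^j$ for some $j\geq0$ with $p^j<q_{\beta_t}$ and $d_j\leq p-2$.
\end{defn}

A critical integer satisfies
\begin{equation}
\label{eq:critical}
1\leq c\leq\frac{p-1}{p}\,q_{\beta_t}.
\end{equation}
If it is prime to $p$, then $c=d_0+1\leq p-1$.

\begin{prop}
\label{prop:wall}
Let $\phi\colon J\to L\otimes N$ be a nonzero $G_FT$-homomorphism. Then there exist $t$, and $c$ critical at $t$, such that $f_{\beta_t}^{(c)}z_{t-1}$ lies in $J$ and its image under $\phi$ is $x_{t-1}$-primitive. In particular,
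$$
\xi-c\beta_t\quad\text{is a weight of $N$.}
$$
\end{prop}

\begin{proof}
The image in question has weight $x_{t-1}\lambda+\xi-c\beta_t$, so the last assertion follows from the first by Lemma \ref{lem:leading}(b).

Put $M=Z/\ker\phi$ and $M_0=J/\ker\phi$. We regard $M_0$ as a nonzero submodule of $L\otimes N$, and we have $M/M_0=L\otimes\xi$. Let $m_t$ be the image of $z_t$ in $M$. Suppose that no pair $(t,c)$ has the required property. We claim that $m_t$ is then $x_t$-primitive for every $t$.

This is clear for $t=0$. Assume it for $t-1$, and write $m,x,\beta,a$ for $m_{t-1},x_{t-1},\beta_t,a(t)$. Let $R=U^x\cap U^{x_t}$. This is the unipotent radical of a parabolic subgroup whose Levi factor has roots $\pm\beta$. If $U_{\pm\beta}$ denote the root subgroups, then $U^x=U_\beta R$ and $U^{x_t}=U_{-\beta}R$. Consider the space
$$
K=\sum_{0\leq c<q_\beta}k\,f_\beta^{(c)}m.
$$
It is stable under $(U_{-\beta})_F$. It is stable under $(U_\beta)_F$ by the commutation relations of $\SL_2$, since $(U_\beta)_F$ fixes $m$. It is fixed pointwise by $R_F$, since $R_F$ fixes $m$ and is normalized by $U_{-\beta}$.

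The vector $v_x\in L$ generates an irreducible module, of highest weight $a$, for the $\SL_2$ attached to $\beta$ \cite[II.2.11]{Ja}. Therefore $f_\beta^{(c)}v_x=0$ if and only if $\binom ac\equiv0\pmod p$. By Lucas' theorem, $f_\beta^{(c)}m$ thus lies in $M_0$ if and only if some digit $c_j$ of $c$ exceeds the corresponding digit $d_j$ of $a$.

Suppose that $K\cap M_0\neq0$. Let $c<q_\beta$ be least such that $f_\beta^{(c)}m$ is a nonzero element of $M_0$. This vector has the highest weight in the $(U_\beta)_F$-module $K\cap M_0$. So it is fixed by $(U_\beta)_F$, as well as by $R_F$, and is $x$-primitive. Choose $j$ with $c_j>d_j$, and put $c'=(d_j+1)p^j$, which is critical at $t$. Then
$$
f_\beta^{(c-c')}f_\beta^{(c')}=\binom{c}{c'}f_\beta^{(c)},
\qquad
\binom{c}{c'}\equiv\binom{c_j}{d_j+1}\not\equiv0\pmod p.
$$
So $f_\beta^{(c')}m$ is also a nonzero element of $M_0$, and $c=c'$ by minimality. The pair $(t,c)$ then has the required property, contrary to our assumption.

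Hence $K\cap M_0=0$. For $0<c<q_\beta$, the vector $f_\beta^{(c)}m_t=f_\beta^{(c)}f_\beta^{(a)}m$ lies in $K$ and maps to zero in $L\otimes\xi$, so it vanishes. Thus $m_t$ is fixed by $(U_{-\beta})_F$ and by $R_F$. This proves the claim.

In particular, $m_l$ is fixed by $U_F^-$. So $M'=\Dist(U_F)m_l$ is a submodule of $M$, and its weights are all $\geq w_0\lambda+\xi$. It maps onto $L\otimes\xi$ by Lemma \ref{lem:leading}(a). As $M_{\lambda+\xi}$ is spanned by the generator $m_0$, we get $M'=M$. Now $M_0$ is nonzero and $U_F^-$ is unipotent, so $M_0$ contains a $w_0$-primitive vector. By Lemma \ref{lem:leading}(b), this vector has weight $w_0\lambda+\gamma$ for a weight $\gamma$ of $N$. Thus $\gamma\geq\xi$, contradicting ($*$).
\end{proof}

\begin{rem}
For $N=k$ the proposition gives $\xi=c\beta$, which recovers the vanishing theorem of Andersen \cite{An} quoted in the introduction. Comparing baby Verma modules for adjacent Borel subgroups is a familiar device; see \cite{AJS}.
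\end{rem}

\section{Proof of Theorem \ref{thm:main} in the ordinary case}
\label{sec:ordinary}

Here $F^*=q\sigma$. We begin by solving the equation that Proposition \ref{prop:wall} produces.

\begin{lemma}
\label{lem:numerical}
Let $\mu\neq0$ be a dominant weight, $\beta$ a positive root, and $\gamma\in X$ with $|\gamma|\leq|\mu|$. Suppose that
$$
q\mu=\gamma+c\beta
$$
for an integer $c$ with $1\leq c\leq q-1$. Then one of the following holds.
\begin{enumerate}[(a)]
\item $\mu=\gamma=\beta$ and $c=q-1$.
\item $\beta=2\mu$.
\item $q=2$, and $0<|\gamma|^2\leq|\theta|^2/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=\langle\mu,\beta^\vee\rangle\geq0$ and $g=\langle\gamma,\beta^\vee\rangle=qb-2c$. The weight $\pi=\mu+s_\beta\mu$ is orthogonal to $\beta$, and
$$
2\mu=b\beta+\pi,\qquad 2\gamma=g\beta+q\pi.
$$
So the inequality $|\gamma|\leq|\mu|$ says that
\begin{equation}
\label{eq:ineq}
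(q^2-1)|\pi|^2\leq(b^2-g^2)|\beta|^2.
\end{equation}
Hence $|g|\leq b$, that is, $(q-1)b\leq2c\leq(q+1)b$. It follows that $b$ is $1$ or $2$.

If $b=2$, then $c=q-1$ and $g=2$, so $\pi=0$. This is (a). If $b=1$ and $\pi=0$, we have (b). Suppose that $b=1$ and $\pi\neq0$, so that $g=0$. The dominant conjugate of $\pi$ pairs with $\theta^\vee$ to at least $1$, whence $|\pi|\geq|\theta|/2\geq|\beta|/2$. Now \eqref{eq:ineq} gives $q^2-1\leq4$. So $q=2$ and $\gamma=\pi$, and \eqref{eq:ineq} gives (c).
\end{proof}

In what follows, type $C_n$ includes $A_1$ and $B_2$. We use the usual coordinates, in which its long roots are the $\pm2\eps_i$ and $\omega_1=\eps_1$.

\begin{prop}
\label{prop:survivors}
Suppose that $\Gamma$ is not $\SU_3(2)$ or $G_2(2)$. Let $\nu\neq0$ be a dominant weight with $E(\nu)\neq0$. Then $q=p$, $\dim E(\nu)=1$, and one of the following holds.
\begin{enumerate}
\item
$p$ is odd, $G$ has type $C_n$, $\nu=\omega_1$, and $\langle\lambda,\alpha_n^\vee\rangle$ is $(p-3)/2$ or $(p-1)/2$.
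\item
$p=2$ and $\nu$ is a root. The simple roots of the same length as $\nu$ are all orthogonal to $\lambda$, and no two of them are adjacent.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\mu=\sigma\nu$, $\xi=q\mu$ and $N=\nabla(\nu)$. By Lemmas \ref{lem:normal} and \ref{lem:frobenius}, $E(\nu)$ embeds in $\Hom_{G_FT}(J,L\otimes N)$. Take any nonzero $\phi$ in the latter space, and any reduced expression of $w_0$. Let $t$ and $c$ be given by Proposition \ref{prop:wall}, and put
$$
\beta=\beta_t,\qquad x=x_{t-1},\qquad y=\phi(f_\beta^{(c)}z_{t-1}),\qquad\gamma=q\mu-c\beta.
$$
Then $y$ is $x$-primitive, with leading term $0\neq u\in N_\gamma$. Lemma \ref{lem:numerical} applies.

We first rule out case (c). By the tables of fundamental weights, a nonzero weight $\gamma$ with $|\gamma|^2\leq|\theta|^2/3$ exists only in types $C_n$, $A_2$ and $G_2$. In the first two it is minuscule, so lies outside the root lattice. On the other hand, $\gamma\equiv2\mu$ and $\gamma\equiv\nu$ modulo the root lattice. This is a contradiction in type $C_n$, and in type $A_2$ if $\sigma=1$. The remaining groups are the two that we excluded.

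So $\beta$ is $\mu$ or $2\mu$. In particular $\beta$ depends only on $\nu$, and $t$ depends only on $\nu$ and the reduced expression.

Suppose that $\beta=2\mu$. A root is divisible by $2$ in $X$ only if it is a long root in type $C_n$. So $\nu=\mu=\eps_1$, the weights of $N$ are the $\pm\eps_i$, and $\gamma=\pm\eps_1$. Thus $2c=q\mp1$. It follows that $p$ is odd and $c$ is prime to $p$. Since $c$ is critical, $c\leq p-1$, which forces $q=p$ and $c=a(t)+1$. As $\alpha(t)$ is long, it is $\alpha_n$. This gives (1).

Suppose that $\beta=\mu=\gamma$ and $c=q-1$. Dominant roots are fixed by $\sigma$, so $\nu=\beta$. Again $c$ is prime to $p$, whence $q=p$ and $a(t)=p-2$. Since $f_\beta f_\beta^{(p-1)}=0$, we have $f_\beta y=0$. Since $2\beta$ is not a weight of $N$, the component of $f_\beta y$ in $L_{x\lambda-\beta}\otimes N_\beta$ is $f_\beta v_x\otimes u$. Hence $f_\beta v_x=0$, so that $a(t)=0$ and $p=2$.

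Now let $\alpha$ be any simple root of the same length as $\beta$, and choose $w$ with $w\alpha=\beta$. Then $ws_\alpha$ is longer than $w$. So there is a reduced expression of $w_0$ with $x_{t-1}=w$ and $\alpha(t)=\alpha$, and the previous paragraph shows that $\langle\lambda,\alpha^\vee\rangle=0$. Suppose that $\alpha'$ is a simple root of the same length adjacent to $\alpha$, and put $\delta=w\alpha'$. As $\lambda$ is orthogonal to $\alpha'$ too, Lemma \ref{lem:leading}(c) gives $e_\delta u=0$. Also $f_\delta u=0$, because $\beta-\delta$ is longer than $\beta$. But $[e_\delta,f_\delta]$ acts on $u$ by $\langle\beta,\delta^\vee\rangle=-1$, a contradiction. This gives (2).

Finally, fix the reduced expression. In both cases $t$ and $c$ do not depend on $\phi$, and $\dim N_\gamma=1$. So $\phi\mapsto u$ is an injective linear map to a line, and $\dim E(\nu)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in the ordinary case]
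The groups $\SU_3(2)$ and $G_2(2)$ are not perfect, so Proposition \ref{prop:survivors} applies. In its case (1), $\Gamma=\Sp_{2n}(p)$. In its case (2), the condition on adjacency excludes the types $A_n$ ($n\geq2$), $D_n$, $E_n$ and $F_4$. So $G$ has type $B_n$ or $C_n$, and $\Gamma=\Sp_{2n}(2)$. For any other $\Gamma$ we therefore have $E(\nu)=0$ for all $\nu\neq0$, and Corollary \ref{cor:filtration} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main} in the Suzuki--Ree case}

Here $q=p^m\sqrt p$, and $m\geq1$ because $\Gamma$ is perfect. Scale the norm so that short roots have length $1$ and long roots have length $\sqrt p$. Let $\theta_s$ be the dominant short root. Then $F^*\theta_s=p^m\theta$ and $F^*\theta=p^{m+1}\theta_s$.

Suppose that $E(\nu)\neq0$ for some $\nu\neq0$. By Lemmas \ref{lem:normal} and \ref{lem:frobenius} and Proposition \ref{prop:wall},
$$
F^*\nu=\gamma+c\beta,
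$$
where $\gamma$ is a weight of $\nabla(\nu)$, $\beta$ is a positive root, and $c$ satisfies \eqref{eq:critical}. For either length of $\beta$ we have $c|\beta|\leq(p-1)p^m$. Hence $(q-1)|\nu|\leq(p-1)p^m$, and since $p$ is $2$ or $3$,
$$
|\nu|\leq\frac{p-1}{\sqrt p-p^{-1}}<\sqrt p.
$$
So $\nu$ is shorter than a long root. This leaves $\nu=\theta_s$ and, in type $B_2$, $\nu=\theta/2$.

If $\nu=\theta/2$, then $F^*\nu=2^m\theta_s$ lies in the root lattice and $\gamma$ does not, which is impossible.

If $\nu=\theta_s$, then $p^m\theta=\gamma+c\beta$, where $\gamma$ is zero or a short root. Suppose that $\beta\neq\theta$. The lines through $\beta$ and $\theta$ meet at an angle of at least $45^\circ$ if $p=2$, and at least $30^\circ$ if $p=3$. The distance from $p^m\theta$ to $\R\beta$ is then at least $2^m$, respectively $3^m\sqrt3/2$. This exceeds $|\gamma|$, a contradiction. So $\beta=\theta$, whence $\gamma=0$ and $c=p^m=q_\beta$. This contradicts \eqref{eq:critical}.

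Thus $E(\nu)=0$ for all $\nu\neq0$, and Corollary \ref{cor:filtration} completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:sp} in odd characteristic}

Let $G=\Sp_{2n}$ and $q=p>2$. The weight $\omega_1$ is minuscule, so $\Delta(\omega_1)=\nabla(\omega_1)=V$, and we may take $\nu_1=\omega_1$. By Proposition \ref{prop:survivors}, $E(\nu_i)=0$ for $i\geq2$. So $\Ext^1_\Gamma(L,L)=D_1$ by Corollary \ref{cor:filtration}. The matrix coefficients of $V$ give a complement to the constants in $I_1$. Since $D_0=0$, we obtain
$$
D_1\cong E(\omega_1)=\Ext^1_G(L\otimes V^F,L\otimes V).
$$
The other assertions of Theorem \ref{thm:sp}(1) are contained in Proposition \ref{prop:survivors}. \qed

\begin{rem}
\label{rem:not-sufficient}
Suppose that $a_n=(p-3)/2$ and $n\geq2$. The leading term $u$ in the proof of Proposition \ref{prop:survivors} then has weight $x\eps_n$, so it is not killed by $e_{x\alpha_{n-1}}$. By Lemma \ref{lem:leading}(c), there is no self-extension if $a_{n-1}=0$.
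\end{rem}

\section{Proof of Theorem \ref{thm:sp} in characteristic two}

Let $q=p=2$ and $n\geq3$. It is convenient to obtain $\Gamma$ from $G=\Spin_{2n+1}$, with roots $\pm\eps_i\pm\eps_j$ and $\pm\eps_i$. Thus in this section $\alpha_n=\eps_n$ is short. We shall use the kernel of the special isogeny, as Dowd and Sin do in \cite{DS}.

The Weyl module $\Delta=\Delta(\eps_1)$ is the orthogonal representation of dimension $2n+1$. The radical of its bilinear form gives an exact sequence
\begin{equation}
\label{eq:weyl}
0\longrightarrow k\overset{\iota}{\longrightarrow}\Delta\longrightarrow V\longrightarrow0,
\end{equation}
in which $V$ is irreducible with weights $\pm\eps_i$. The dual $\nabla=\Delta^*=\nabla(\eps_1)$ contains $V$ as the annihilator of $\iota(k)$, with quotient $k$.

The action on $V$ defines the special isogeny $G\to\Sp_{2n}$, which identifies $\Gamma$ with $\Sp_{2n}(2)$. Its kernel $A$ lies in $G_F$, and is an extension of the first Frobenius kernel of $\mathbb G_a^{2n}$ by $\mu_2$. So $H^*(A,k)$ is the symmetric algebra on $H^1(A,k)$ \cite[I.4.27]{Ja}. The latter has weights $\pm\eps_i$, and therefore
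\begin{equation}
\label{eq:cohA}
H^j(A,k)\cong S^jV\quad\text{as $G$-modules}.
\end{equation}
The image of $G_FT$ in $\Sp_{2n}$ is $H_1T'$. Here $T'$ is the image of $T$, the subgroup $H=\SO_{2n}$ has roots $\pm\eps_i\pm\eps_j$, and $H_1$ is its first Frobenius kernel.

We may take $\nu_1=\eps_1$. There are adjacent long simple roots, so Proposition \ref{prop:survivors} and Corollary \ref{cor:filtration} give
$$
\Ext^1_\Gamma(L,L)=D_1\hookrightarrow E(\eps_1),\qquad\dim E(\eps_1)\leq1.
$$
They also show that these spaces vanish unless $\langle\lambda,\alpha_n^\vee\rangle=0$. So we assume that $\lambda=\sum_{i<n}a_i\omega_i$. For $i<n$ we have $\omega_i=\eps_1+\cdots+\eps_i$ for both groups. Hence $L$ is the pull-back of the irreducible representation of $\Sp_{2n}$ with the same highest weight, and $A$ acts trivially on it.

For a finite-dimensional representation $N$ of $\Sp_{2n}$, define the $G$-module
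$$
\Phi(N)=\Hom_{G_F}(L,L\otimes N).
$$
Its weights lie in $2X$, and it embeds in $N$ as a $T$-module by Lemma \ref{lem:leading}(d). In particular, $\Phi(V)=0$ and $\Phi(k)=k$.

The next two propositions prove Theorem \ref{thm:sp}(2).

\begin{prop}
If $E(\eps_1)\neq0$, then $a_i=1$ for all $i<n$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:normal}, $\Ext^1_{G_FT}(L\otimes2\eps_1,L\otimes\nabla)\neq0$. Since $2\eps_1$ is not a root of $G$, Lemma \ref{lem:frobenius} and Proposition \ref{prop:wall} with $N=k$ give $\Ext^1_{G_FT}(L\otimes2\eps_1,L)=0$. Therefore
$$
\Ext^1_{G_FT}(L\otimes2\eps_1,L\otimes V)\neq0.
$$
The corresponding group for $G_FT/A=H_1T'$ vanishes, because the weights of the two modules lie in different cosets of the root lattice of $H$. The inflation--restriction sequence for $A$, together with \eqref{eq:cohA}, now shows that $2\eps_1$ is a weight of $\Phi(V\otimes V)$.

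For $i<n$, the $W$-conjugate $2\eps_{i+1}$ is then a weight of $\Phi(V\otimes V)$ as well. So $L\otimes V\otimes V$ contains a $1$-primitive vector with leading term $u_{i+1}\otimes u_{i+1}$, where $u_j\in V$ has weight $\eps_j$. But $e_{\alpha_i}$ sends this leading term to a nonzero multiple of $u_i\otimes u_{i+1}+u_{i+1}\otimes u_i$. By Lemma \ref{lem:leading}(c), $a_i\neq0$.
\end{proof}

\begin{prop}
If $\lambda=\omega_1+\cdots+\omega_{n-1}$, then $D_1\neq0$.
\end{prop}

\begin{proof}
The module $L$ is irreducible for $G_F$ \cite[II.3.15]{Ja}, hence for $H_1T'$. Its highest weight $(n-1,\dots,1,0)$ is half the sum of the positive roots of $H$. So $L$ is the Steinberg module of $H_1T'$. It is a baby Verma module, and it is projective for $H_1$ \cite[II.3.18, II.10.2]{Ja}, hence for the subgroup $G_F/A$. The spectral sequence of $A$ in $G_F$ therefore degenerates. By \eqref{eq:cohA} it gives isomorphisms of $G$-modules
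\begin{equation}
\label{eq:phi}
\Ext^j_{G_F}(L,L\otimes N)\cong\Phi(S^jV\otimes N)
\end{equation}
for representations $N$ of $\Sp_{2n}$.

\smallskip
\emph{A nonzero element of $E(\eps_1)$.}
The highest weight of $L\otimes V\otimes V$ is $\lambda+2\eps_1$, and $L\otimes2\eps_1$ is the baby Verma module of $H_1T'$ with that highest weight. So $2\eps_1$ is a weight of $\Phi(V\otimes V)$. It is a maximal weight, being maximal in $V\otimes V$. We obtain a nonzero $G$-homomorphism
$$
\kappa\colon\Delta^F\longrightarrow\Phi(V\otimes V)\cong\Ext^1_{G_F}(L,L\otimes V).
$$
By Lemma \ref{lem:normal}, it is the restriction of a nonzero class
$$
\zeta\in\Ext^1_G(L\otimes\Delta^F,L\otimes V)=\Ext^1_G(L,L\otimes V\otimes\nabla^F).
$$
The same lemma gives $\Hom_G(L\otimes\Delta^F,L)=0$. So the inclusion $V\subset\nabla$ takes $\zeta$ to a nonzero element of $E(\eps_1)$. It remains to show that this element comes from $D_1$.

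\smallskip
\emph{The obstruction.}
Let $\eta\in\Ext^1_G(V,k)$ be the class of \eqref{eq:weyl}. Consider the Yoneda product
$$
o=(1_L\otimes\eta)\circ\zeta\circ(1_L\otimes\iota^F)\in\Ext^2_G(L,L).
$$
We claim that $o=0$. Its restriction to $G_F$ is the image of $\iota(1)$ under the $G$-homomorphism
$$
\eta_*\circ\kappa\colon\Delta^F\longrightarrow\Ext^2_{G_F}(L,L)\cong\Phi(S^2V).
$$
The squares span a submodule $V^F$ of $S^2V$, so $\Phi(S^2V)$ contains $\Phi(V^F)\cong V^F$. The weight $2\eps_1$ has multiplicity one in $S^2V$, so the weight space $\Phi(S^2V)_{2\eps_1}$ lies in this copy of $V^F$. As $\Delta^F$ is generated by a vector of weight $2\eps_1$, its whole image lies there. But $0$ is not a weight of $V^F$, so $\iota(1)$ maps to zero.

On the other hand, $H^2(G/G_F,k)=0$, and $\Ext^1_{G_F}(L,L)\cong\Phi(V)=0$ by \eqref{eq:phi}. The spectral sequence of $G_F$ in $G$ then shows that restriction to $G_F$ is injective on $\Ext^2_G(L,L)$. This proves the claim.

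\smallskip
\emph{The lift.}
Put $C=(\Delta\otimes\nabla^F)/(\iota(k)\otimes V^F)$. It fits into an exact sequence
$$
0\longrightarrow k\longrightarrow C\longrightarrow V\otimes\nabla^F\longrightarrow0,
$$
obtained by tensoring \eqref{eq:weyl} with $\nabla^F$ and pushing out along the transpose of $\iota^F$. The connecting homomorphism therefore sends $\zeta$ to $\pm o=0$. So $\zeta$ lifts to a class $\tilde\zeta\in\Ext^1_G(L,L\otimes C)$.

Taking matrix coefficients is a $G\times G$-homomorphism $\Delta\otimes\nabla\to k[G]$. Its image lies in $I_1$, since $\Hom_G(\Delta,\nabla(\nu_i))=0$ for $i\neq1$. It kills $\iota(k)\otimes V$, and so induces a $G$-homomorphism $C\to I_1$. The space of $G\times G$-homomorphisms $\Delta\otimes\nabla\to\nabla\otimes\nabla$ is one-dimensional, and $\Delta$ has non-constant matrix coefficients. Hence the composite $C\to I_1/I_0$ is a nonzero multiple of the natural map
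$$
C\longrightarrow V\otimes\nabla^F\hookrightarrow\nabla\otimes\nabla^F.
$$
Thus the image of $\tilde\zeta$ in $D_1$ maps to a nonzero element of $E(\eps_1)$, and $D_1\neq0$.
\end{proof}

\section{A question of lifting}

Self-extensions are tied to the question of lifting $L$ to characteristic zero, as Tiep and Zalesskii observed in \cite{TZ}. We recall the connection, which gives both an application of our theorems and the examples needed for Corollary \ref{cor:list}. Let $\Lambda$ be the ring of Witt vectors of $k$.

\begin{prop}
\label{prop:lift}
If $\Ext^1_\Gamma(L,L)=0$, then the universal deformation ring of $L$ is a quotient of $\Lambda$. Consequently at most one ordinary character of $\Gamma$ reduces modulo $p$ to the Brauer character of $L$, and its values are unramified at $p$.
\end{prop}

\begin{proof}
The universal deformation ring is a complete local Noetherian $\Lambda$-algebra with residue field $k$, and its reduction modulo $p$ has tangent space $\Ext^1_\Gamma(L,L)$ \cite{dSL}. If this space is zero, the ring is a quotient of $\Lambda$. Every lift of $L$ is a specialization of the universal one, which gives the second assertion.
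\end{proof}

By Theorem \ref{thm:main}, this conclusion holds for all irreducible representations of all perfect groups $\Gamma$ other than $\Sp_{2n}(p)$.

\begin{proof}[Proof of Corollary \ref{cor:list}]
The groups $\Gamma$ which are not perfect are $\SL_2(2)$, $\SL_2(3)$, $\Sp_4(2)$, and the five in the statement \cite[Theorem 24.17]{MT}. So the condition is necessary by Theorem \ref{thm:main}.

Each of these eight groups is generated by $p$-elements, and so has a quotient of order $p$. Its trivial representation therefore has a self-extension. The groups $\Sp_{2n}(2)$ with $n\geq3$ are covered by Theorem \ref{thm:sp}(2). For odd $p$ we use the examples of \cite{TZ}. The two constituents of a Weil representation of $\Sp_{2n}(p)$, of dimensions $(p^n\pm1)/2$, stay irreducible modulo $p$ \cite{ZS}. Their characters take values involving $\sqrt{(-1)^{(p-1)/2}p}$ on transvections. By Proposition \ref{prop:lift}, their reductions have self-extensions.
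\end{proof}

\end{document}
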